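\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\MC}{\textsc{Max-Cut}\xspace}
\newcommand{\HK}{\textsc{Hidden Kernel}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dens}{\mathrm{dens}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bT}{\mathbf{T}}

\begin{document}

\title{The Threshold for Approximating Max-Cut\\ with Interactive Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}
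\maketitle

\begin{abstract}
Two players who split the edges of an $n$-vertex graph can $2/3$-approximate its \MC value with one message of $O(\log n)$ bits. We show that no amount of interaction improves this ratio at polylogarithmic cost: every randomized protocol with ratio $2/3+\eps$ must communicate $2^{(\log n)^{\Omega_\eps(1)}}$ bits. More generally, for every fixed number $K$ of players, the best ratio achievable with polylogarithmic communication is exactly $2^{K-1}/(2^K-1)$. We also show that beating $\frac12+\frac1{2K}$, which is $3/4$ for two players, requires polynomial communication. The hard instances at the threshold hide a random halfspace in the Reed--Muller short code.
\end{abstract}

\section{Introduction}

A graph that outgrows one machine is usually stored on several, each holding some of the edges. The scarce resource is then communication. One would like to estimate parameters of the whole graph from very few bits, ideally polylogarithmic in the number $n$ of vertices. The standard abstraction is the \emph{blackboard model}. Here $K$ players hold disjoint sets of edges on a common vertex set, share random coins, and take turns writing bits that everyone can read. Only the total number of bits is charged, and the number of rounds is unrestricted. For $K=2$ this is ordinary two-party communication.

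\paragraph{Cut problems.}
With $\tilde O(n/\eps^2)$ bits each, the players can exchange cut sparsifiers~\cite{BK96} and learn every cut within factor $1+\eps$. The main test case for smaller budgets has been \MC, by which we mean estimating the value of a maximum cut. Counting the edges gives ratio $1/2$. Streaming algorithms with small space cannot do better, whether they make one pass~\cite{KKS15,KK19} or many~\cite{FMW25,FMW26}.

Two players \emph{can} do better. Kogan and Krauthgamer~\cite{KK15} observed that two thirds of the sum of the players' own optima is a $2/3$-approximation. They proved that one-way protocols need polynomial communication to beat $4/5$, and they asked for the complexity of approximating \MC in the multi-round two-party model.

\paragraph{The role of interaction.}
There are good reasons to expect interaction to help. The Boolean Hidden Hypermatching problem~\cite{VY11}, which underlies the one-way bound, becomes trivial if one short message may travel in the other direction. Moreover, interaction achieves $3/4$ on bipartite graphs, which are the usual yes-instances. The player with more edges two-colors each of her components and flips each coloring at random. This cuts all her edges and, in expectation, at least half of the others, and the players can estimate the value of this cut by sampling. So to go below $3/4$, one needs a graph that has an almost perfect cut even though the cuts that one player can find miss most of the other player's edges.

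\subsection{Our Results}

We answer the question of~\cite{KK15} by showing that $2/3$ is the exact threshold for polylogarithmic two-party communication. In fact, we determine the threshold for every fixed number of players. It is
\[
  \alpha_K=\frac{2^{K-1}}{2^K-1},
  \qquad\text{that is,}\qquad
  \alpha_2=\tfrac23,\quad \alpha_3=\tfrac47,\quad \alpha_4=\tfrac8{15},\quad\dots
\]
Ratio $\alpha_K$ is achieved deterministically when each player writes one number. Ratio $\alpha_K+\eps$ requires $2^{(\log n)^{\gamma}}$ bits for some $\gamma=\gamma(K,\eps)>0$, even with randomness and unlimited interaction (Theorem~\ref{thm:main}).

This bound exceeds every power of $\log n$, but it is not polynomial in $n$, and we do not know whether a polynomial bound holds right above $\alpha_K$. We do prove a polynomial bound for every ratio above $\frac12+\frac1{2K}$ (Theorem~\ref{thm:poly}). For two players this lowers the ratio $4/5$ of~\cite{KK15} to $3/4$ and removes the restriction to one message, although our exponent is smaller. See Section~\ref{sec:MC} for details.

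\medskip
The proofs have two ingredients. The first is a lower bound for a two-party problem that we call \HK. The players' inputs jointly encode many independent edges of a weighted graph, which is either a fixed graph or a planted variant that depends on a secret. We show that the two cases look alike to short protocols, provided that the neighbors of any single vertex look alike to an observer with little information about the secret. This is proved in Section~\ref{sec:HK}.

\medskip
The second ingredient is a graph with a large family of sparse cuts, each of which passes next to almost every vertex, in directions that look random. We obtain it in Section~\ref{sec:short} from halfspaces in the short code. In the resulting two-party instance, Alice's edges have total weight $2/3$ and ask nearby points to lie on the same side. Bob's edges have weight $1/3$ and ask some even closer points to lie on opposite sides. Normally these requests conflict. In the planted case one of Alice's many sparse cuts grants almost all of them, but the players cannot detect that it exists.

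\paragraph{Related Work.}
Assadi, Kol, Saxena and Yu~\cite{AKSY20} proved polynomial two-party lower bounds for $(1-\eps)$-approximation with $o(\log\frac1\eps)$ rounds, and Assadi and N~\cite{AN21} improved the resulting tradeoff for streaming. For exact weighted \MC, two-party reductions appear in~\cite{BCD19}. The closest work is by Fei, Minzer and Wang~\cite{FMW25,FMW26}, who prove an $\Omega(\sqrt n)$ blackboard lower bound for ratio $1/2+\eps$ with unlimited rounds. Each of their players holds a sparse matching, so the number of players is a large constant that grows as $\eps\to0$. These results do not locate the threshold for any fixed $K$.

Several of our tools are borrowed. Section~\ref{sec:HK} follows the approach of G\"o\"os, Pitassi and Watson~\cite{GPW17} and of~\cite{FMW25}, which splits a player's input into an exposed part and a pseudorandom part. Where~\cite{FMW25} uses global hypercontractivity, a cruder direct estimate suffices for us. We also use the presampling idea from cryptography~\cite{Unr07,CDGS18}. The \HK problem is a relative of two-party distribution testing~\cite{AMN19}. The short code is due to Barak et al.~\cite{BGH15}, and cutting by a random hyperplane goes back to Goemans and Williamson~\cite{GW95}.

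\section{Approximating \MC with $K$ Players}
\label{sec:MC}

Write $\OPT(G)$ for the maximum cut value of $G$. A protocol gives an \emph{$\alpha$-approximation} if on every input, with probability at least $2/3$, a designated player outputs a number in $[\alpha\,\OPT(G),\OPT(G)]$. Both theorems below hold for simple unweighted graphs and all sufficiently large $n$. Logarithms are to base $2$.

\begin{theorem}\label{thm:main}
Fix $K\ge2$ and $\eps\in(0,\frac14)$. Every randomized $K$-player protocol that gives an $(\alpha_K+\eps)$-approximation of \MC, with any number of rounds, communicates at least $2^{(\log n)^\gamma}$ bits, where $\gamma=\Omega\big(1/(K+\log\frac1\eps)\big)$.
\end{theorem}

\begin{theorem}\label{thm:poly}
Fix $K\ge2$ and $\eps\in(0,\frac14)$. Every randomized $K$-player protocol that gives a $(\frac12+\frac1{2K}+\eps)$-approximation of \MC, with any number of rounds, communicates $n^{\Omega(1/K)}$ bits.
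\end{theorem}

We build the hard instances by adding one player at a time. Each step uses a two-party problem, played between the new player and all the previous ones together.

\subsection{The \HK Problem}

Unless stated otherwise, finite sets carry the uniform probability measure, $\ip fg=\E[fg]$, and densities are relative to this measure. Let $\Lambda=\F_2^h$ and $M=2^h$. A \emph{kernel} is a symmetric function $\kappa:\Lambda^2\to\R_{\ge0}$ with $\E_v\kappa(u,v)=1$ for all $u$. Thus each row is a probability density, and $\kappa\le M$ pointwise. We identify $\kappa$ with the operator $(\kappa f)(u)=\E_v\kappa(u,v)f(v)$, which has norm $1$. Throughout, $\tau>0$ is a sufficiently small constant, and $o(1)$ refers to $R\to\infty$.

\begin{definition}[Gadget]\label{def:gadget}
Let $h^{20}\le R\le M$. A \emph{$(\tau,R)$-gadget} consists of a kernel $\kappa_0$, a positive semidefinite kernel $T$, a random variable $\theta$, and, for each value of $\theta$, two kernels $\kappa^+_\theta,\kappa^-_\theta$ and a cut $z_\theta:\Lambda\to\{\pm1\}$. They must satisfy the following.
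\begin{itemize}
\item[(G1)] The kernels $\kappa_0$ and $\kappa_\theta^\pm$ are at least $\tau$ pointwise.
\item[(G2)] If a distribution $\rho$ has density at most $2^{R^{1/3}}$ relative to the law of $\theta$, then for both signs and every $u\in\Lambda$,
\[
 \E_v\big|\E_{\theta\sim\rho}\,\kappa_\theta^\pm(u,v)-\kappa_0(u,v)\big|\le R^{-1/5}.
\]
\item[(G3)] For every $\theta$, each of $\ip{z_\theta}{Tz_\theta}$, $\ip{z_\theta}{\kappa^+_\theta z_\theta}$ and $-\ip{z_\theta}{\kappa^-_\theta z_\theta}$ is at least $1-\sqrt\tau$.
\end{itemize}
\end{definition}

In words, $z_\theta$ cuts almost no edge of $T$ or $\kappa^+_\theta$, and almost every edge of $\kappa^-_\theta$. Yet the rows of both $\kappa_\theta^\pm$ look like those of $\kappa_0$ to anyone who knows only $R^{1/3}$ bits about $\theta$. We use two gadgets, one for each theorem.

\begin{lemma}[Short-code gadget]\label{lem:short}
Let $d=\lceil3\log\frac1\tau\rceil$. For every large $R=2^r$ there is a $(\tau,R)$-gadget with $h\le(r+1)^d$ and
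$\|T^{1/2}(I-\kappa_0^2)T^{1/2}\|\le3\tau$.
\end{lemma}

We prove this lemma in Section~\ref{sec:short}. The second gadget is elementary.

\begin{lemma}[Plain gadget]\label{lem:plain}
For every large $M=2^h$ there is a $(\tau,M)$-gadget in which $T$ is the identity operator and $\kappa_0\equiv1$.
\end{lemma}

\begin{proof}
Let $\theta:\Lambda\to\{\pm1\}$ be uniform subject to $\E_u\theta(u)=0$. Set $z_\theta=\theta$ and $\kappa_\theta^\pm(u,v)=1\pm(1-\tau)\theta(u)\theta(v)$. Properties (G1) and (G3) are clear. The left-hand side of (G2) is at most $\E_\rho|\ip s\theta|$ for some fixed $s:\Lambda\to\{\pm1\}$. A uniformly random function is balanced with probability at least $1/(M+1)$. Hence Hoeffding's inequality bounds this expectation by $M^{-1/4}+2^{M^{1/3}}\cdot2(M+1)e^{-\sqrt M/2}\le M^{-1/5}$.
\end{proof}

\begin{definition}[\HK]
Fix a gadget, an integer $L$ and signs $\sigma_1,\dots,\sigma_L$, all known to both players. Let $m=M^{30}$.
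\begin{itemize}
\item Alice gets $x=(u_1,\dots,u_L,a_1,\dots,a_m)\in\Lambda^{L+m}$.
\item Bob gets $p=(p_1,\dots,p_L)$, where each \emph{pointer} $p_i=(y_i,b_i)$ lies in $[m]\times\Lambda$.
\end{itemize}
The $i$-th \emph{hidden pair} is $e_i=(u_i,\,b_i+a_{y_i})$. The \emph{null} distribution $\nu_0$ and the \emph{planted} distribution $\nu_1$ on $(x,p)$ have densities
\[
 \prod_{i=1}^L\kappa_0(e_i)
 \qquad\text{and}\qquad
 \E_\theta\prod_{i=1}^L\kappa_\theta^{\sigma_i}(e_i),
\]
respectively. The goal is to distinguish them.
\end{definition}

Averaging over the $b_i$ shows that $x$ is uniform under both distributions. Averaging over the $u_i$ shows the same for $p$.

\begin{theorem}\label{thm:HK}
For a $(\tau,R)$-gadget and $L\le M^{O(1)}$, every protocol with at most $R^{1/20}$ bits distinguishes $\nu_0$ from $\nu_1$ with advantage $o(1)$. The bound is uniform over the protocol and the signs.
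\end{theorem}

We prove this in Section~\ref{sec:HK}.

\subsection{Adding a Player}

A \emph{$k$-player instance} on $n$ vertices is a list $A_1,\dots,A_k$ of symmetric $n\times n$ matrices with entries in $[0,1]$ and zero diagonal. We denote it by its sum $A$. The cut $\sigma\in\{\pm1\}^n$ has weight $\frac n4(\ip1{A1}-\ip\sigma{A\sigma})$.

\begin{definition}
Suppose that $|\ip1{A1}-\Delta|\le\delta$. We call $A$ a \emph{$(\Delta,\delta)$-yes instance} if some \emph{witness} $\sigma\in\{\pm1\}^n$ has $\ip\sigma{A\sigma}\le-\Delta+\delta$. We call it a \emph{$(\Delta,\delta)$-no instance} if
\begin{equation}\label{eq:no}
 \ip f{Af}\ge(\Delta+1)(\E f)^2-(1+\delta)\|f\|^2\qquad\text{for all }f\in\R^n .
\end{equation}
\end{definition}

A yes instance is almost bipartite. A no instance behaves like the complete graph on $\Delta+1$ vertices. For $\Delta\ge1$ and small $\delta$, each of its cuts contains at most a $\frac12+\frac1{2\Delta}+O(\delta)$ fraction of the weight.

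Let $A$ be a $k$-player instance on $n$ vertices, and let $\omega\ge1$ be a constant. Put $L=nM^{33}$, and give each index $i\in[L]$ a fixed class $w_i\in[n]$, with $M^{33}$ indices in each class. An input $(x,p)$ of \HK then defines a $(k+1)$-player instance $A'$ on the vertex set $[L]\times\{\pm1\}$, as follows.
\begin{itemize}
\item Each old player $j\le k$ joins $(i,s)$ to $(i',s)$ with weight $A_j(w_i,w_{i'})/M^2$, for both signs $s$ and whenever $p_i=p_{i'}$.
\item The new player joins $(i,1)$ to $(i',-1)$ with weight $\omega\,T(u_i,u_{i'})/L$, for all $i,i'$.
\end{itemize}
Thus the old players hold many disjoint blow-ups of $A$, which they can build from $p$ and their own matrices. The new player needs only $x$. All weights are at most $1$ when $M$ is large.

\begin{lemma}\label{lem:add}
Let $n\le M^{O(1)}$ and $\delta\le1\le\Delta$. Use either the short-code gadget with $\omega=\Delta+1$, or the plain gadget with $\omega=1$. Then the following hold for some $\delta'=\delta+O(\Delta\sqrt\tau)$.
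\begin{enumerate}
\item If $A$ is a $(\Delta,\delta)$-yes instance with witness $\sigma$, and $(x,p)\sim\nu_1$ with signs $\sigma_i=\sigma(w_i)$, then $A'$ is a $(\Delta+\omega,\delta')$-yes instance with probability $1-o(1)$.
\item If $A$ is a $(\Delta,\delta)$-no instance and $(x,p)\sim\nu_0$, then $A'$ is a $(\Delta+\omega,\delta')$-no instance with probability $1-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first pass to an idealized vertex set. Condition on $a_1,\dots,a_m$, and in the planted case also on $\theta$. For a pointer value $q=(y,b)$ let $v(q)=b+a_y$. This is uniform in $\Lambda$ when $q$ is uniform. The \emph{type} of index $i$ is $t_i=(w_i,p_i,u_i)$. Let $\pi$ be the following distribution on types $(w,q,u)$. Choose $w$ and $q$ uniformly and independently, and choose $u$ from row $v(q)$ of the relevant kernel, which is $\kappa_0$ or $\kappa_\theta^{\sigma(w)}$. Note that $u$ is uniform under $\pi$.

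The types of different indices are independent, and by (G1) each type $t$ occurs $L\pi(t)\ge\tau M$ times in expectation. There are $M^{O(1)}$ types. By a Chernoff bound, with probability $1-o(1)$ every type occurs $(1\pm\tau)L\pi(t)$ times, which we assume from now on. For $f:[L]\to\R$ define $\bar f(t)=\frac1{L\pi(t)}\sum_{i:t_i=t}f(i)$. Then
\begin{equation}\label{eq:bar}
 \E_\pi\bar f=\E f,\qquad \|\bar f\|_\pi^2\le(1+\tau)\|f\|^2 .
\end{equation}

Define two symmetric operators on $L^2(\pi)$, both with nonnegative entries. The first is given by
\[
 \ip f{\bB f}=\E_q\ip{f_q}{Af_q},\qquad\text{where } f_q(w)=\E_\pi[f\mid w,q].
\]
The second is $\bT=UTU^*$, where the isometry $U:L^2(\Lambda)\to L^2(\pi)$ views a function of $u$ as a function of the type. Write a function on the vertices of $A'$ as $F(i,s)=g(i)+sf(i)$. Then $\E F=\E g$ and $\|F\|^2=\|g\|^2+\|f\|^2$. Since $M^{-2}=nmM/L$, the definition of $A'$ gives
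\begin{equation}\label{eq:split}
 \ip F{A'F}=\ip{\bar g}{(\bB+\omega\bT)\bar g}+\ip{\bar f}{(\bB-\omega\bT)\bar f}.
\end{equation}
If $f$ is a $\pm1$-valued function of the type, then $\bar f=(1\pm\tau)f$ pointwise. Dropping the bars for such functions therefore changes \eqref{eq:split} by $O(\Delta\tau)$. In particular, $\ip1{A'1}=\ip1{A1}+\omega\pm O(\Delta\tau)$ in both cases, as required.

\emph{The yes case.} Take $g=0$ and $f=z_\theta(u)$. Then $\ip f{\bT f}\ge1-\sqrt\tau$ by (G3). Also $f_q(w)=(\kappa_\theta^{\sigma(w)}z_\theta)(v(q))$ lies in $[-1,1]$, so (G3) gives
$\E_q|f_q(w)-\sigma(w)z_\theta(v(q))|\le\sqrt\tau$ for every $w$. Hence
$\ip f{\bB f}\le\ip\sigma{A\sigma}+2\sqrt\tau\ip1{A1}$. By \eqref{eq:split}, $F(i,s)=s\,z_\theta(u_i)$ is a witness.

\emph{The no case.} Let $Q$ be conditional expectation given $q$, and $Q'$ conditional expectation given $(w,q)$. Applying \eqref{eq:no} for each $q$, we get for all $f\in L^2(\pi)$
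\begin{equation}\label{eq:B}
 \ip f{\bB f}\ge(\Delta+1)\|Qf\|^2-(1+\delta)\|Q'f\|^2 .
\end{equation}
Since $T$ is positive semidefinite and fixes constants, $\ip f{\bT f}\ge(\E f)^2$. Therefore
\[
 \ip f{(\bB+\omega\bT)f}\ge(\Delta+\omega+1)(\E f)^2-(1+\delta)\|f\|^2 .
\]
By \eqref{eq:bar} and \eqref{eq:split}, it remains to show that
\begin{equation}\label{eq:odd}
 \ip f{(\bB-\omega\bT)f}\ge-\big(1+\delta+O(\Delta\sqrt\tau)\big)\|f\|^2 .
\end{equation}

For the short-code gadget, observe that $U^*QU=\kappa_0^2$. Thus
\[
 \|T^{1/2}U^*(I-Q)\|^2=\|T^{1/2}(I-\kappa_0^2)T^{1/2}\|\le3\tau ,
\]
and so $\ip f{\bT f}\le(\|Qf\|+\sqrt{3\tau}\|f\|)^2\le\|Qf\|^2+O(\sqrt\tau)\|f\|^2$. As $\omega=\Delta+1$, combining this with \eqref{eq:B} proves \eqref{eq:odd}.

For the plain gadget, $\bT$ is conditional expectation given $u$, and $u$ is independent of $(w,q)$. Hence $\|Q'f\|^2+\ip f{\bT f}\le\|f\|^2+(\E f)^2$. Since $\|Qf\|^2\ge(\E f)^2$, inequality \eqref{eq:odd} again follows from \eqref{eq:B}.
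\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:poly}}

For Theorem~\ref{thm:main} use the short-code gadget and let $\Delta_k=2^k-1$. For Theorem~\ref{thm:poly} use the plain gadget and let $\Delta_k=k$. In both cases the ratio to be ruled out is $\frac12+\frac1{2\Delta_K}+\eps$. Choose $\tau$ so that $\sqrt\tau$ is a sufficiently small constant times $\eps2^{-K}$.

We define distributions $\mathcal Y_k$ and $\mathcal N_k$ on $k$-player instances. Both $\mathcal Y_1$ and $\mathcal N_1$ are a single edge of weight $1$, which is a $(1,0)$-yes instance and also a $(1,0)$-no instance. To sample $\mathcal N_{k+1}$, draw $A\sim\mathcal N_k$ and $(x,p)\sim\nu_0$, and form $A'$. To sample $\mathcal Y_{k+1}$, draw $A\sim\mathcal Y_k$, let $\sigma$ be a maximum cut of $A$, draw $(x,p)\sim\nu_1$ with signs $\sigma(w_i)$, and form $A'$. By Lemma~\ref{lem:add}, with probability $1-o(1)$ the distributions $\mathcal Y_K$ and $\mathcal N_K$ produce $(\Delta_K,\delta)$-yes and $(\Delta_K,\delta)$-no instances, respectively, where $\delta=O(2^K\sqrt\tau)\le\eps/100$. These instances have $N\le M^{33K}$ vertices.

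We claim that protocols with at most $R^{1/20}$ bits distinguish $\mathcal Y_k$ from $\mathcal N_k$ with advantage $o(1)$. This is trivial for $k=1$. For the inductive step, let $\mathcal H$ be the distribution of $A'$ when $A\sim\mathcal Y_k$ and $(x,p)\sim\nu_0$.
\begin{itemize}
\item To compare $\mathcal Y_{k+1}$ with $\mathcal H$, fix $A$. Alice simulates the new player and Bob simulates all the old ones, so Theorem~\ref{thm:HK} applies.
\item To compare $\mathcal H$ with $\mathcal N_{k+1}$, note that in both of them $(x,p)\sim\nu_0$ is independent of $A$. The $k$ old players can sample it from public coins and simulate the new player, so the induction hypothesis applies.
\end{itemize}

It remains to remove the weights. Replace each vertex by a cloud of $N$ vertices. Using public coins, assign each pair of vertices to a uniformly random player. If a pair lies in the clouds of $w$ and $w'$ and is assigned to player $j$, she makes it an edge with probability $A_j(w,w')$. The result is a simple graph $G$, split among the players, whose edges appear independently with probabilities $A(w,w')/K$.

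The expected size of a cut in $G$ is multilinear in the fractions of the clouds that lie on one side. Its maximum is therefore $(N^2/K)\OPT(A)=\Theta(N^3)$. There are $2^{N^2}$ cuts, so a Chernoff bound and a union bound give $\OPT(G)=(1\pm o(1))(N^2/K)\OPT(A)$ with probability $1-o(1)$. Finally, $\OPT(A)\ge\frac N2(\Delta_K-\delta)$ in a yes instance, and $\OPT(A)\le\frac N4(\Delta_K+1+2\delta)$ in a no instance. A protocol with ratio $\frac12+\frac1{2\Delta_K}+\eps$ thus distinguishes $\mathcal Y_K$ from $\mathcal N_K$ with advantage $\frac13-o(1)$, using one extra bit to announce the answer. It must communicate at least $R^{1/20}-1$ bits.

Given $n$, take the largest power of two $R$ for which $M^{66K}\le n$, and pad $G$ with isolated vertices. For the short-code gadget, $\log R=\Omega((\frac{\log n}{K})^{1/d})$ with $d=O(K+\log\frac1\eps)$. This proves Theorem~\ref{thm:main} with $\gamma=1/(2d)$. For the plain gadget, $R=M=n^{\Omega(1/K)}$, which proves Theorem~\ref{thm:poly}. \qed

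\subsection{An $\alpha_K$-Approximation with $O(K\log n)$ Bits}

The ratio in Theorem~\ref{thm:main} is tight. This follows by a direct extension of the two-player argument of~\cite{KK15}.

\begin{proposition}
If $G$ is the edge-disjoint union of $G_1,\dots,G_K$, then
\[
 \alpha_K\sum_j\OPT(G_j)\le\OPT(G)\le\sum_j\OPT(G_j).
\]
\end{proposition}

\begin{proof}
For the upper bound, restrict a maximum cut of $G$ to each $G_j$. For the lower bound, let $C_j:V\to\F_2$ be a maximum cut of $G_j$, and consider the cut $\sum_j\lambda_jC_j$ for a uniformly random nonzero $\lambda\in\F_2^K$. If an edge $uv$ of $G_j$ is cut by $C_j$, then the vector $(C_i(u)+C_i(v))_{i\in[K]}$ is nonzero. The edge is therefore cut for exactly $2^{K-1}$ of the $2^K-1$ choices of $\lambda$.
\end{proof}

Hence the players obtain an $\alpha_K$-approximation by each writing $\OPT(G_j)$.

\section{The Communication Complexity of \HK}
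\label{sec:HK}

In this section we prove Theorem~\ref{thm:HK}. We modify the protocol so that it explicitly exposes a few hidden pairs. We then show that the other pairs have almost no effect on the transcript, and that each exposed pair behaves like a sample from a single row of its kernel.

By averaging we may assume that the protocol is deterministic and sends exactly $c=\lfloor R^{1/20}\rfloor$ bits. Note that $h\le c\le M^{1/20}$. Let $\mu$ denote the uniform measure.

\subsection{Refining the Protocol}

A distribution on a product space is \emph{$C$-spread} if its marginal on every set $J$ of coordinates has density at most $C^{|J|}$. We identify a set with the uniform distribution on it. When some coordinates of a set $X$ have been declared fixed, $\dens(X)$ denotes its relative size in the space of the remaining coordinates. We use the density-restoring partition of~\cite{GPW17}.

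\begin{lemma}\label{lem:part}
Let $C>1$. Every nonempty subset $X$ of a finite product space has a partition $X_1,X_2,\dots$ such that each $X_k$ is fixed on a set $I_k$ of coordinates and is $C$-spread on the rest. Moreover,
\[
 \dens(X_k)\ge C^{|I_k|}\,q_k\,\dens(X),\qquad\text{where } q_k=|X_k\cup X_{k+1}\cup\cdots|/|X| ,
\]
and each part is identified by $I_k$ together with its value on $I_k$.
\end{lemma}

\begin{proof}
In the set that remains, choose a maximal $I$ such that some value has marginal density at least $C^{|I|}$ on $I$. The empty set qualifies. Remove the elements with this value as the next part, and repeat. Each part is spread by the maximality of $I$.
\end{proof}

The \emph{refined protocol} maintains a rectangle $\cX\times\cP$ and a set $F\subseteq[L]$ of \emph{exposed} indices, which is initially empty. The other indices are \emph{free}. It makes one step for each bit of the original protocol. If the bit is Alice's, she simply sends it. If the bit is Bob's, he sends it, applies Lemma~\ref{lem:part} with $C=4$ to the free pointers of his new set, and announces the part that contains $p$. This fixes $p_i$ for all $i$ in some set $I$. Alice then announces $u_i$ and $a_{y_i}$ for $i\in I$, and $I$ is added to $F$.

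A \emph{node} is a state reached after a whole number of steps. At every node, the pairs $e_i$ with $i\in F$ are constant on $\cX\times\cP$, and $\cP$ is $4$-spread on the free pointers. A node with $|F|\le3c$ is described by the original transcript and at most $3c$ records of the form $(\text{step},i,p_i,u_i,a_{y_i})$. So there are at most $2^{D/2}$ such nodes, for some integer $D$ with $6ch\le D=O(ch)$. In particular, $D\le M$. Call a node \emph{regular} if $|F|\le3c$ and $\mu(\cX),\mu(\cP)\ge2^{-D}$.

\begin{lemma}\label{lem:regular}
Under $\nu_0$, with probability $1-o(1)$ all the visited nodes are regular.
\end{lemma}

\begin{proof}
Fix a string of $c$ bits to serve as Alice's bits in the original protocol. Then the evolution of $\cP$ and $F$ is a function of $p$ alone, because Bob ignores her other announcements. Let $p$ be uniform, and consider $Z=2^{|F|}\dens(\cP)^{-1/2}$. In expectation, Bob's bit multiplies $Z$ by at most $\sqrt2$. The partition multiplies it by at most $\sum_k(q_k-q_{k+1})q_k^{-1/2}\le\int_0^1q^{-1/2}dq=2$. So at the end $\E\,2^{|F|}\le\E Z\le3^c$, and $\Pr[|F|>3c]\le(3/8)^c$. Since $p$ is uniform under $\nu_0$, a union bound over the $2^c$ strings shows that $|F|$ exceeds $3c$ with probability at most $(3/4)^c$.

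Both marginals of $\nu_0$ are uniform, so $\nu_0(\cX\times\cP)\le\min\{\mu(\cX),\mu(\cP)\}$. The irregular nodes with $|F|\le3c$ therefore have total probability at most $2^{D/2}2^{-D}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:HK}}

For $J\subseteq[L]$ write $\kappa_0(J)=\prod_{i\in J}\kappa_0(e_i)$ and $\kappa_\theta(J)=\prod_{i\in J}\kappa^{\sigma_i}_\theta(e_i)$. We need two lemmas, which we prove below. In both, $\E_{\cX\times\cP}$ is over the \emph{uniform} distribution on the rectangle.

\begin{lemma}\label{lem:free}
At a regular node, for any kernels $\kappa_i\ge\tau$,
\[
 \Big|\E_{\cX\times\cP}\prod_{i\notin F}\kappa_i(e_i)-1\Big|\le\frac1M .
\]
\end{lemma}

\begin{lemma}\label{lem:step}
Consider a regular node at which Bob speaks, and let $I=I(p)$ be the set exposed in this step. Let $\rho$ be the law of $\theta$ reweighted in proportion to $\kappa_\theta(F)$. Define
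\[
 \Gamma(x,p)=\big(\kappa_0(I)-\E_{\theta\sim\rho}\,\kappa_\theta(I)\big)_+
\]
if $|F\cup I|\le3c$, and $\Gamma=0$ otherwise. Then $\E_{\cX\times\cP}\Gamma\le9cR^{-1/5}+2/M$.
\end{lemma}

For a node $N$, put
\[
 W(N)=\mu(\cX\times\cP)\,\kappa_0(F),\qquad r(N)=\E_\theta\kappa_\theta(F)/\kappa_0(F).
\]
By Lemma~\ref{lem:free}, a regular node has $\nu_0(N)=(1\pm\frac1M)W(N)$ and $\nu_1(N)=(1\pm\frac1M)W(N)r(N)$. Hence
\[
 (\nu_0(N)-\nu_1(N))_+\le\nu_0(N)\big(\tfrac2M+(1-r(N))_+\big).
\]
The root has $r=1$, and Alice's steps do not change $r$. So at a leaf, $(1-r)_+$ is at most the sum of $(1-r(N')/r(N))_+$ over Bob's steps $N\to N'$ on the path to it. For such a step between regular nodes, $\Gamma$ is constant on $N'$, and
\[
 W(N')\big(1-r(N')/r(N)\big)_+=\kappa_0(F)\,\mu(N')\,\Gamma .
\]
Summing over the regular children $N'$ of $N$ gives at most $W(N)\,\E_N\Gamma$. The regular nodes at each depth are disjoint, so their values $W(N)$ sum to at most $2$. By Lemmas~\ref{lem:regular} and~\ref{lem:step}, the total variation distance between the two distributions of the leaf is therefore at most
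\[
 o(1)+\tfrac2M+4c\big(9cR^{-1/5}+\tfrac2M\big)=o(1).
\]
The leaf determines the original transcript, so the theorem follows. \qed

\subsubsection{Proof of Lemma~\ref{lem:free}}

The \emph{degree} of a character of $\Lambda^k$ is the number of coordinates on which it is nontrivial. We use the hypercontractive inequality for product spaces~\cite[Theorem 10.21]{OD14}. It implies that if $f:\Lambda^k\to\R$ has degree at most $s$, then
\begin{equation}\label{eq:hyper}
 \|f\|_D\le(DM)^{s/2}\|f\|_2 .
\end{equation}
Let $\alpha(x)$ be the density of $\cX$, and let $\beta(y,b)$ be the density of $\cP$ on the free pointers. Both are at most $2^D$. Let $D'$ be the exponent dual to $D$. Then $\|\alpha\|_{D'}\le2$. Applying H\"older's inequality and \eqref{eq:hyper} to the part of $\alpha$ of degree at most $2s$, we get
\begin{equation}\label{eq:level}
 \sum_{\deg\chi\le2s}\hat\alpha(\chi)^2\le4(DM)^{2s}.
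\end{equation}

Write $\kappa_i=1+n_i$. The function $n_i$ has mean zero in each argument, and its Fourier coefficients lie in $[-1,1]$. Its operator norm is at most $1-\tau$, because $(\kappa_i-\tau)/(1-\tau)$ is a kernel. Expanding the product, we must bound $\sum_{s\ge1}S_s$, where
\[
 S_s=\sum_{|J|=s}\E_{\cX\times\cP}\prod_{i\in J}n_i(u_i,b_i+a_{y_i})
\]
and $J$ ranges over sets of free indices.

\emph{Large $s$.} Let $s_0=\lceil3D/\tau\rceil$. Fix everything except the free $u_i$ and $b_i$. The term of $J$ then involves only the parts $\alpha^{=J}$ and $\beta^{=J}$ spanned by characters with support exactly $J$. It is at most $(1-\tau)^{|J|}\|\alpha^{=J}\|_2\|\beta^{=J}\|_2$ in absolute value. By Cauchy--Schwarz,
$|\sum_{s>s_0}S_s|\le(1-\tau)^{s_0}2^{2D}\le2^{-D}$.

\emph{Small $s$.} Let $1\le s\le s_0$, and define
\[
 g_J(y,b)=\E_{x\in\cX}\prod_{i\in J}n_i(u_i,b_i+a_{y_i}),\qquad g=\sum_{|J|=s}g_J ,
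\]
so that $S_s=\E[\beta g]$. For fixed $y$, the functions $g_J(y,\cdot)$ are orthogonal and have degree $s$. Let $\beta(y)$ be the marginal density of $y$. Then $\|\beta(y,\cdot)\|_{D'}\le2\beta(y)^{1-1/D}$, and so
\begin{align}
 |S_s|&\le2(DM)^{s/2}\,\E_y\big[\beta(y)^{1-1/D}\|g(y,\cdot)\|_2\big]
 \le2(DM)^{s/2}\Big(\E_y\big[\beta(y)\|g(y,\cdot)\|_2^2\big]\Big)^{1/2}\notag\\
 &\le2(DM)^{s/2}\Big(4^s\sum_{|J|=s}\|g_J\|_2^2\Big)^{1/2}.\label{eq:Ss}
\end{align}
The first inequality is H\"older's inequality with \eqref{eq:hyper}. The second is Cauchy--Schwarz, using $\E\beta(y)^{1-2/D}\le1$. The third holds because $g_J$ depends only on the pointers in $J$, and $\cP$ is $4$-spread.

To bound $\|g_J\|_2$, expand each $n_i$ in characters. Let $\chi=(\chi_i)_{i\in J}$ and $\psi=(\psi_i)_{i\in J}$ range over tuples of nontrivial characters of $\Lambda$. Let $\psi_y$ be the character $a\mapsto\prod_{i\in J}\psi_i(a_{y_i})$ of $\Lambda^m$. The coefficient of $\prod_i\psi_i(b_i)$ in $g_J(y,\cdot)$ has absolute value at most $\sum_\chi|\hat\alpha(\chi,\psi_y)|$. Therefore
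\[
 \|g_J\|_2^2\le M^s\sum_\psi\sum_\chi\E_y\,\hat\alpha(\chi,\psi_y)^2 .
\]
We claim that $\Pr_y[\psi_y=\varphi]\le(8s/m)^{s/2}$ for every character $\varphi$ of degree at most $s$. Indeed, if $\psi_y=\varphi$, then every value $y_i$ outside the support of $\varphi$ occurs at least twice. So for at least half of the $i\in J$, the value $y_i$ lies in that support or repeats an earlier value. Given the earlier values, this has probability at most $2s/m$. A union bound over the $2^s$ subsets of $J$ proves the claim.

There are at most $M^s$ tuples $\psi$ for each $J$, and $\chi$ determines $J$. The claim and \eqref{eq:level} thus give
\[
 \sum_{|J|=s}\|g_J\|_2^2\le M^{2s}(8s/m)^{s/2}\cdot4(DM)^{2s}.
\]
Substitute this in \eqref{eq:Ss}, and use $D\le M$, $8s\le M^2$ and $m=M^{30}$. We obtain $|S_s|\le4(2M^{-3})^s$. The total over all $s$ is at most $16M^{-3}+2^{-D}\le1/M$. \qed

\subsubsection{Proof of Lemma~\ref{lem:step}}

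The danger is that Alice's past messages have biased \emph{both} endpoints of a newly exposed pair. We show that they essentially bias only a few of her coordinates, and that Bob's pointers are unlikely to connect two of these.

For the analysis only, partition $\cX\subseteq\Lambda^{L+m}$ using Lemma~\ref{lem:part} with $C=1+\frac1{6c}$. The parts with $q_k<2^{-D}$ make up at most a $2^{-D}$ fraction of $\cX$. Since $\Gamma\le M^{3c}$, they contribute at most $1/M$.

Consider any other part, and let $Q$ be the set of coordinates that it fixes. From $1\ge C^{|Q|}2^{-2D}$ we get $|Q|\le12cD\le M^2$. Let $\mu_Q$ be the distribution that agrees with this part on $Q$ and is uniform elsewhere. For each $p$, the function $\Gamma(\cdot,p)$ is nonnegative and depends on at most $6c$ coordinates. Its expectation over the part is therefore at most $C^{6c}<3$ times its expectation under $\mu_Q$. So it suffices to prove
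\begin{equation}\label{eq:ideal}
 \E_{p\in\cP}\,\E_{x\sim\mu_Q}\Gamma\le3cR^{-1/5}+\tfrac1{3M}.
\end{equation}

Call a free index $i$ \emph{pinned} if the coordinate $u_i$ belongs to $Q$. A pinned index $i$ \emph{clashes} if the coordinate $a_{y_i}$ belongs to $Q$, or if $y_i=y_{i'}$ for some pinned $i'<i$. Let $k(p)$ be the number of clashing indices.

\emph{Inputs with clashes.} We have $\E_{\mu_Q}\Gamma\le\E_{\mu_Q}\kappa_0(I)\le M^{k(p)}$. To see this, bound the factor of each clashing index by $M$. Then average over $u_i$ for the unpinned $i\in I$. Finally, average over $a_{y_i}$ for the remaining $i\in I$; these are distinct coordinates outside $Q$.

There are at most $|Q|^k(2|Q|)^k$ ways to choose $k$ pinned indices and a cause of the clash for each. Each choice defines an event that involves at most $2k$ free pointers and has uniform probability $m^{-k}$. As $\cP$ is $4$-spread, $\Pr_{p\in\cP}[k(p)\ge k]\le(32|Q|^2/m)^k$. The inputs with clashes thus contribute at most $\sum_{k\ge1}(32M^{-25})^k\le\frac1{3M}$ to \eqref{eq:ideal}.

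\emph{Inputs without clashes.} Fix $p$ with $k(p)=0$ and $|F\cup I|\le3c$. For any kernels $\kappa_i$, the product $\prod_{i\in I}\kappa_i(e_i)$ is the density, relative to $\mu_Q$, of the following process.
\begin{enumerate}
\item For each pinned $i\in I$, draw $v_i$ from row $u_i$ of $\kappa_i$, and set $a_{y_i}=v_i+b_i$.
\item Draw the other coordinates $a_y$ outside $Q$ uniformly.
\item For each unpinned $i\in I$, draw $u_i$ from row $b_i+a_{y_i}$ of $\kappa_i$. Draw all remaining coordinates outside $Q$ uniformly.
\end{enumerate}
Hence $\E_{\mu_Q}\Gamma$ is the total variation distance between this process run with $\kappa_0$, and the same process run with $\kappa_\theta^{\sigma_i}$ for $\theta\sim\rho$.

In the latter process, given the history, the next draw from a row is distributed as that row of $\E_{\theta\sim\rho'}\kappa_\theta^{\sigma_i}$. Here $\rho'$ is the law of $\theta$ reweighted by at most $3c$ factors, each lying in $[\tau,M]$. Its density is at most $(M/\tau)^{3c}\le2^{6c^2}\le2^{R^{1/3}}$. By (G2), each of the at most $3c$ such draws can be coupled with its counterpart, except with probability $R^{-1/5}$. This proves \eqref{eq:ideal}. \qed

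\section{Hiding a Cut in the Short Code}
\label{sec:short}

In this section we prove Lemma~\ref{lem:short}. The hidden cut is a random halfspace, and $\kappa^-_\theta$ favors the rare short edges that jump across it. This preference is hard to notice, because the edges at any vertex are spread evenly over $R$ dimensions.

\subsection{The Construction}

Let $\Lambda$ be the space of functions $\F_2^r\to\F_2$ of degree at most $d$. Its dimension satisfies $r<h\le(r+1)^d$, so $h^{20}\le R\le M$ for large $r$. Embed $\Lambda$ in the unit sphere of $\R^R$ by
\[
 \Phi(u)=R^{-1/2}\big((-1)^{u(a)}\big)_{a\in\F_2^r}.
\]
In $\R^R$ we use the standard dot product and the Euclidean norm $|\cdot|$.

A \emph{step} is a product $\ell$ of $d$ independent uniformly random affine functions. The bits $\ell(a)$ are pairwise independent, and each equals $1$ with probability $q=2^{-d}\le\tau^3$. Put $\lambda=1-2q$. Let $S$ be the kernel of the walk that moves from $u$ to $u+\ell$, and set
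\[
 \kappa_0(u,v)=(1-\tau)S(u,v)+\tau,\qquad T=S^{2k},\qquad\text{where }k=\lceil1/\tau\rceil .
\]
Then $T$ is positive semidefinite and commutes with $\kappa_0$. The operator $T^{1/2}(I-\kappa_0^2)T^{1/2}$ vanishes on constants. On a mean-zero eigenvector of $S$ with eigenvalue $x$, its eigenvalue is nonnegative and satisfies
\[
 x^{2k}\big(1-(1-\tau)^2x^2\big)\le x^{2k}(1-x^2)+2\tau\le3\tau .
\]
This is the norm bound in the lemma.

Let $\theta$ be a standard Gaussian vector in $\R^R$; we will later condition it on a likely event. Put $G(u)=\theta\cdot\Phi(u)$ and $z_\theta(u)=\operatorname{sign}G(u)$, with $\operatorname{sign}0=1$. Fix an even Lipschitz function $\phi:\R\to[0,1]$ that has bounded support and equals $1$ on $[-1/\tau,1/\tau]$. Define
\[
 H(g,g')=1+\phi(g)\phi(g')\Big(e^{-2\lambda gg'/(1-\lambda^2)}-1\Big).
\]
This function is symmetric, nonnegative, bounded and Lipschitz, with bounds that depend only on $\tau$. The exponential is the density of $N(-\lambda g,1-\lambda^2)$ relative to $N(\lambda g,1-\lambda^2)$. Since $\phi$ is even, it follows that
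\begin{equation}\label{eq:H}
 \E_{g'\sim N(\lambda g,1-\lambda^2)}H(g,g')=1\qquad\text{for every }g\in\R .
\end{equation}
Up to smoothing and a small correction, $\kappa^-_\theta$ will be $S_\theta(u,v)=S(u,v)\,H(G(u),G(v))$.

\subsection{Proof of Lemma~\ref{lem:short}}

We first show that any fixed test fails to distinguish a row of $S_\theta$ from the same row of $S$, with overwhelming probability. Let $\eta=R^{-1/4}$. The implied constants in the next claim depend on $\tau$.

\begin{claim}\label{cl:row}
For every $u\in\Lambda$ and $s:\Lambda\to[-1,1]$,
\[
 \Pr_\theta\Big[\big|\E_v\,s(v)\big(S_\theta(u,v)-S(u,v)\big)\big|>\eta\Big]\le e^{-\Omega(\sqrt R)} .
\]
\end{claim}

\begin{proof}
Let $\xi_\ell=\Phi(u+\ell)-\lambda\Phi(u)$. The expression inside the absolute value equals $f(G(u),\theta)$, where
\[
 f(g,\theta)=\E_\ell\,s(u+\ell)\big(H(g,\,\lambda g+\theta\cdot\xi_\ell)-1\big).
\]
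The coordinates of $\xi_\ell$ are pairwise independent and are bounded by $2R^{-1/2}$. Each has mean zero and variance $(1-\lambda^2)/R$. Consequently,
\[
 \E_\ell\,\xi_\ell\xi_\ell^{\mathsf T}=\frac{1-\lambda^2}R\,I
 \qquad\text{and}\qquad
 \E_\ell\Big||\xi_\ell|-\sqrt{1-\lambda^2}\Big|=O(R^{-1/2}).
\]
Fix a real number $g$. By the first identity and Cauchy--Schwarz, $f(g,\cdot)$ is $O(R^{-1/2})$-Lipschitz. Since $\theta\cdot\xi_\ell\sim N(0,|\xi_\ell|^2)$, the second estimate and \eqref{eq:H} give $|\E_\theta f(g,\theta)|=O(R^{-1/2})$. Gaussian concentration now yields $\Pr[|f(g,\theta)|>\eta/2]\le e^{-\Omega(\sqrt R)}$.

Finally, $f$ is $O(1)$-Lipschitz in $g$, and it vanishes when $g$ is outside the support of $\phi$. A union bound over a net of $O(1/\eta)$ points shows that $\sup_g|f(g,\theta)|\le\eta$, except with probability $e^{-\Omega(\sqrt R)}$.
\end{proof}

We next show that $z_\theta$ is a sparse cut in $S$ and $T$, and an almost perfect cut in $S_\theta$. From here on, $O(\tau)$ hides only absolute constants. A random hyperplane separates two unit vectors with dot product $x$ with probability $\arccos(x)/\pi\le\sqrt{(1-x)/2}$. After $j$ steps of the walk, the expected dot product is $\lambda^j\ge1-2jq$. By concavity, for $j\in\{1,2k\}$,
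\begin{equation}\label{eq:sparse}
 \E_\theta\big[1-\ip{z_\theta}{S^jz_\theta}\big]\le2\sqrt{jq}=O(\tau).
\end{equation}
Now suppose that $gg'\ge0$. Then $H(g,g')\le1$. If moreover $|g|,|g'|\in[\tau,1/\tau]$, then $H(g,g')\le e^{-\tau^2/(4q)}=O(\tau)$. Each $G(u)$ is a standard Gaussian, so $|G(u)|$ leaves this interval with probability $O(\tau)$. Hence
\begin{equation}\label{eq:cross}
 \E_\theta\,\E_{u,v}\big[S_\theta(u,v)\,\mathbf 1\{z_\theta(u)=z_\theta(v)\}\big]=O(\tau).
\end{equation}

Call $\theta$ \emph{good} if the three nonnegative quantities averaged over $\theta$ in \eqref{eq:sparse} and \eqref{eq:cross} are at most $\sqrt\tau/4$, and every row of $S_\theta$ has mean $1\pm\eta$. Apply Markov's inequality to the first condition. For the second, apply Claim~\ref{cl:row} with $s\equiv1$, and take a union bound over the $M=2^{\operatorname{polylog}R}$ rows. We find that $\theta$ is good with probability at least $1/2$. The random variable of the gadget is $\theta$ conditioned on being good.

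For good $\theta$, define $\Delta(u)=1-\E_vS_\theta(u,v)/(1+\eta)$, which lies in $[0,2\eta]$. Then
\[
 S'_\theta(u,v)=\frac{S_\theta(u,v)}{1+\eta}+\frac{\Delta(u)\Delta(v)}{\E\Delta}
\]
is a kernel, where the last term is omitted if $\Delta\equiv0$. Each of its rows is within $L^1$ distance $3\eta$ of the same row of $S_\theta$. Set
\[
 \kappa^+_\theta=\kappa_0,\qquad \kappa^-_\theta(u,v)=(1-\tau)S'_\theta(u,v)+\tau .
\]

Property (G1) is immediate. For (G3), goodness gives
\[
 \ip{z_\theta}{Tz_\theta}\ge1-\tfrac{\sqrt\tau}4,\qquad
 \ip{z_\theta}{Sz_\theta}\ge1-\tfrac{\sqrt\tau}4,\qquad
 \ip{z_\theta}{S'_\theta z_\theta}\le-1+\tfrac{\sqrt\tau}2+6\eta ,
\]
and mixing with the constant kernel changes the last two by at most $2\tau$.

Property (G2) is trivial for $\kappa^+_\theta$. For $\kappa^-_\theta$, fix $\rho$ and $u$, and let $s(v)$ be the sign of $\E_\rho S_\theta(u,v)-S(u,v)$. The density of $\rho$ relative to the Gaussian measure is at most $2\cdot2^{R^{1/3}}$. Since $H$ is bounded, Claim~\ref{cl:row} gives
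\[
 \E_v\big|\E_\rho S_\theta(u,v)-S(u,v)\big|\le\eta+2^{R^{1/3}}e^{-\Omega(\sqrt R)}\le2\eta .
\]
The left-hand side of (G2) is thus at most $5\eta\le R^{-1/5}$ for large $R$. \qed

\section{Future Directions}

We close with three problems that our results leave open.

\begin{description}
\item[Between $2/3$ and $3/4$.] Can two players beat $2/3$ with $n^{o(1)}$ bits? Our bound is subpolynomial only because the short code has size quasi-polynomial in $R$. A gadget as in Lemma~\ref{lem:short} with $M=R^{O(1)}$ would give a polynomial bound above $\alpha_K$ for every $K$. We do not know whether such a gadget exists.

\item[The exponent.] We did not optimize the exponent in Theorem~\ref{thm:poly}. What is the best two-party ratio achievable with $n^\delta$ bits, as a function of $\delta\in(0,1)$?

\item[General CSPs.] For multi-pass streaming, the basic linear program gives the threshold of every constraint satisfaction problem; see~\cite{FMW26}. Is there a similar description when the number of players is fixed? In particular, for which CSPs does interaction improve the ratio achievable with polylogarithmic communication?
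\end{description}

{\small
\begin{thebibliography}{CDGS18}

\bibitem[AKSY20]{AKSY20}
S.~Assadi, G.~Kol, R.~R. Saxena, and H.~Yu.
Multi-pass graph streaming lower bounds for cycle counting, MAX-CUT, matching size, and other problems.
In \emph{FOCS}, 2020. arXiv:2009.03038.

\bibitem[AMN19]{AMN19}
A.~Andoni, T.~Malkin, and N.~Shekel Nosatzki.
Two party distribution testing: Communication and security.
In \emph{ICALP}, 2019. arXiv:1811.04065.

\bibitem[AN21]{AN21}
S.~Assadi and Vishvajeet N.
Graph streaming lower bounds for parameter estimation and property testing via a streaming XOR lemma.
In \emph{STOC}, 2021.

\bibitem[BCD+19]{BCD19}
N.~Bachrach, K.~Censor-Hillel, M.~Dory, Y.~Efron, D.~Leitersdorf, and A.~Paz.
Hardness of distributed optimization.
In \emph{PODC}, 2019. arXiv:1905.10284.

\bibitem[BGH+15]{BGH15}
B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra, and D.~Steurer.
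Making the long code shorter.
\emph{SIAM Journal on Computing}, 44(5), 2015.

\bibitem[BK96]{BK96}
A.~A. Bencz\'ur and D.~R. Karger.
Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time.
In \emph{STOC}, 1996.

\bibitem[CDGS18]{CDGS18}
S.~Coretti, Y.~Dodis, S.~Guo, and J.~Steinberger.
Random oracles and non-uniformity.
In \emph{EUROCRYPT}, 2018.

\bibitem[FMW25]{FMW25}
Y.~Fei, D.~Minzer, and S.~Wang.
Multi-pass streaming lower bounds for approximating Max-Cut.
arXiv:2503.23404, 2025.

\bibitem[FMW26]{FMW26}
Y.~Fei, D.~Minzer, and S.~Wang.
Near-optimal space lower bounds for streaming CSPs.
arXiv:2604.01400, 2026.

\bibitem[GPW17]{GPW17}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Query-to-communication lifting for BPP.
In \emph{FOCS}, 2017. arXiv:1703.07666.

\bibitem[GW95]{GW95}
M.~X. Goemans and D.~P. Williamson.
Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming.
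\emph{Journal of the ACM}, 42(6), 1995.

\bibitem[KK15]{KK15}
D.~Kogan and R.~Krauthgamer.
Sketching cuts in graphs and hypergraphs.
In \emph{ITCS}, 2015. arXiv:1409.2391.

\bibitem[KK19]{KK19}
M.~Kapralov and D.~Krachun.
An optimal space lower bound for approximating MAX-CUT.
In \emph{STOC}, 2019. arXiv:1811.10879.

\bibitem[KKS15]{KKS15}
M.~Kapralov, S.~Khanna, and M.~Sudan.
Streaming lower bounds for approximating MAX-CUT.
In \emph{SODA}, 2015. arXiv:1409.2138.

\bibitem[O'D14]{OD14}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem[Unr07]{Unr07}
D.~Unruh.
Random oracles and auxiliary input.
In \emph{CRYPTO}, 2007.

\bibitem[VY11]{VY11}
E.~Verbin and W.~Yu.
The streaming complexity of cycle counting, sorting by reversals, and other problems.
In \emph{SODA}, 2011.

\end{thebibliography}
}

\end{document}
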